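\documentclass[pre,aps,showpacs]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Anomalous logarithmic scaling of a randomly advected scalar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Logarithmic scaling of structure functions is derived, without closure or perturbation theory, for a passive scalar in the Kraichnan model at large Schmidt number. Between the diffusive scale $\eta_B$ and the viscous scale, the structure functions of all real orders $p>1$ obey $S_p\sim[\ln(r/\eta_B)]^{\zeta_p/\zeta_2}$, where $\zeta_p$ are the inertial-range exponents. The bounds are uniform in the Reynolds number and continue through the crossover to the power laws, which establishes extended self-similarity across both ranges. Inertial-range scaling is not assumed. We prove that the exponents $\zeta_p$ exist and are anomalous for every $p\neq2$, in every dimension $d\ge2$ and for every roughness of the velocity.
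\end{abstract}

\pacs{47.27.-i, 47.27.Gs, 47.51.+a}

\maketitle

In the inertial range of turbulence, the structure functions of the velocity and of passive scalars are believed to follow power laws $S_p\sim r^{\zeta_p}$, with exponents that are not proportional to $p$ \cite{frisch,fgv}. The power laws are lost as $r$ approaches the Kolmogorov scale $\eta$, but the relation among different orders persists. This is Extended Self-Similarity (ESS) \cite{ben},
$$
S_p(r)\sim f(r)^{\zeta_p},\eqno(1)
$$
with one function $f$ for all $p$. Sreenivasan and Bershadskii \cite{sb} fitted velocity and temperature data by powers of $\ln(r/\eta)$. They found that the normalized exponents of the logarithm agree with those of the inertial range, and left the agreement unexplained.

We derive both the logarithmic form and the agreement of exponents for a scalar in Kraichnan's white-in-time flow \cite{kr} at large Schmidt number. Between the Batchelor scale $\eta_B$ and $\eta$ the result is
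$$
S_p(r)\sim[\ln(r/\eta_B)]^{\zeta_p/\zeta_2}.\eqno(2)
$$
The reason is a time delay. The scalar at a point is an average over a cloud of backward trajectories. Two clouds started at distance $r$ leave each other's viscous neighbourhood before either has itself grown to size $\eta$, and the lead is a time $T\propto\ln(r/\eta_B)$. During this time they separate like two points, by Richardson's law, to the inertial-range distance $T^{1/\zeta_2}$. The increment across $r$ is thus an inertial-range increment across that distance.

Earlier theories of ESS used a closure for the dissipative term of the same model \cite{slp}, or the subdominant corrections in Burgers flow \cite{cfr}. The case $p=2$ of (2) is Batchelor's law \cite{bat}. When the scalar is injected inside the smooth range of the flow, the higher orders are known to have the normal logarithmic exponents $p/2$ \cite{cfkl1,fgv}. The logarithmic delay in the separation of a pair is also known \cite{ey}.

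The inertial-range anomaly of the Kraichnan model was found by formal expansions in the roughness and in $1/d$ \cite{gk,cfkl2}. Rigorous results concern the second order and its consequences \cite{dgp,row}, and the loss of higher-order regularity near $t=0$ for suitably rough initial data \cite{bp}. For a different, frozen random flow, Armstrong and Zahedi \cite{az} have proved anomalous scaling when the Hurst exponent is small. We know of no earlier derivation of (2) for $p\ne2$, and of no earlier proof that the Kraichnan exponents exist and are anomalous.

The scalar starts from a uniform gradient in $\mathbb R^d$, $d\ge2$, and obeys
$$
\partial_t\theta+u\cdot\nabla\theta=\kappa\nabla^2\theta,\qquad\theta(x,0)=G\cdot x,\eqno(3)
$$
in the Stratonovich sense. The velocity is centred and Gaussian, and its increments have covariance $2D^{ij}_\eta(r)\delta(t-t')$, where
$$
D_\eta^{ij}(r)=c_0\int(1-\cos k\cdot r)\Big(\delta^{ij}-\frac{k^ik^j}{k^2}\Big)\frac{e^{-\eta^2k^2}}{k^{d+\xi}}\,d^dk,\qquad0<\xi<2.\eqno(4)
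$$
Put $\gamma=2-\xi$ and $\alpha=d/\gamma$. We choose $c_0$ so that the longitudinal component $D_\eta(r)$ equals $r^\xi/\gamma^2$ at $\eta=0$. For $r\ll\eta$ it is $\lambda r^2/d$, where $\lambda\propto\eta^{-\gamma}$ is the Lyapunov exponent. The outer scale of the scalar is $L=t^{1/\gamma}$, so that $L/\eta$ measures the Reynolds number. We define
$$
\eta_B^2=\frac{2d\kappa}{\lambda},\quad Sc=\frac{\eta^2}{\eta_B^2}\ge1,\quad
T(r)=\frac1\lambda\ln^+\frac{\min(r,\eta)}{\eta_B},\quad t_B=T(\eta),\quad\bar t=t_B+\frac1\lambda,\eqno(5)
$$
where $\ln^+=\max(\ln,0)$.

Let $S_p(r,t)=\langle|\theta(x+r,t)-\theta(x,t)|^p\rangle$, averaged over the direction of $G$ and normalized so that $S_p(r,0)=r^p$. Let $S_p^0$ be its limit as $\eta\to0$ at $Sc=1$, which is shown below to exist. We write $\|X\|_p=\langle|X|^p\rangle^{1/p}$. The positive constants $c$, $C$, $\beta$ depend only on $d,\xi,p$ and may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$. The following three statements hold for every real $p>1$.

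(A) {\it There is an exponent $\zeta_p>0$ such that}
$$
S_p^0(r,t)\asymp L^p(r/L)^{\zeta_p},\qquad0<r\le L,\eqno(6)
$$
{\it and}
$$
\zeta_2=\gamma,\qquad\zeta_p<p\zeta_2/2\quad(p>2),\qquad\zeta_p>p\zeta_2/2\quad(p<2).\eqno(7)
$$

(B) {\it For all $Sc\ge1$ and $\bar t\le r^\gamma\le t$,}
$$
S_p(r,t)=S_p^0(r,t)\big[1+O\big((\bar t/r^\gamma)^\beta\big)\big].\eqno(8)
$$

(C) {\it Fix $\delta>0$. As $Sc\to\infty$, uniformly for $t\ge2t_B$, $r\ge\eta_BSc^{\,\delta}$ and $r^\gamma\le\min(t,t_B/\delta)$,}
$$
S_p(r,t)=[1+o(1)]\,\big\langle S_p^0({\cal R}_{T(r)},\,t-t_B)\big\rangle.\eqno(9)
$$

Here ${\cal R}_s$ is the Richardson separation of a pair at $\eta=\kappa=0$, started from $r$. Its power ${\cal R}^\gamma$ is the squared Bessel process with generator $y\partial_y^2+\alpha\partial_y$, which never returns to zero because $\alpha>1$. Explicitly, ${\cal R}_s^\gamma/s$ has the gamma distribution of shape $\alpha+j$, where $j$ is a Poisson variable of mean $r^\gamma/s$.

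All positive moments of ${\cal R}_s^\gamma/(r^\gamma+s)$ are therefore of order one. Also $S_p^0\asymp r^p$ for $r\ge L$. Hence (A)--(C) combine into
$$
S_p(r,t)\asymp L^p\left[\frac{T(r)+r^\gamma}{t}\right]^{\zeta_p/\zeta_2},\qquad\eta_BSc^{\,\delta}\le r\le L.\eqno(10)
$$
This holds for all $t\ge2t_B$ once $Sc$ exceeds a threshold depending on $\delta,p,d,\xi$, and the constants do not depend on $\delta$. Equation (10) is ESS with an explicit $f$. For $r\le\eta$ we have $r^\gamma\le C/\lambda\ll T(r)$, and it reduces to (2).

The proof has seven steps. The first three obtain estimates from the motion of two particles. The fourth and fifth prove (A), and the last two prove (B) and (C).

\medskip
The first step concerns the separation of a pair. Each particle moves with the velocity $u$ and has its own Brownian motion of diffusivity $\kappa$. The distance $R_s$, with $R_0=r$, is a diffusion with generator \cite{fgv}
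$$
{\cal M}=r^{1-d}\partial_r\,r^{d-1}a(r)\,\partial_r,\qquad a=D_\eta+2\kappa.\eqno(11)
$$
In this step we need only $0<\kappa\le C\eta^\xi$. From (4), $D_\eta\asymp\min(\lambda r^2,r^\xi)$ and $D_\eta=D_0+O(\eta^\xi)$, while $D_\eta=(\lambda r^2/d)[1+O(r^2/\eta^2)]$ for $r\le\eta$. For $p\ge2$ we have ${\cal M}r^p\le C(r^\xi+\kappa)r^{p-2}$. H\"older's inequality then gives, for every $p$,
$$
\|R_s\|_p^\gamma\le\max(r,\eta)^\gamma+Cs.\eqno(12)
$$
The same properties of $D_\eta$ give
$$
F(r)\equiv\frac1d\int_0^r\frac{\rho\,d\rho}{a(\rho)}=T(r)+\frac{r^\gamma}\alpha+O(E(r,0)),\qquad
E(r,s)\equiv\lambda^{-\xi/2}(r^\gamma+s+\lambda^{-1})^{\gamma/2}.\eqno(13)
$$
For $\rho>\eta$ we have bounded the relative error $(\eta/\rho)^\xi$ of the integrand by $(\eta/\rho)^{\xi\gamma/2}$. Since ${\cal M}F=1$, the process $F(R_s)-s$ is a martingale, and so
$$
\langle R_s^\gamma\rangle=r^\gamma+\alpha\big[s+T(r)-\langle T(R_s)\rangle\big]+O(E(r,s)).\eqno(14)
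$$

Now let $\eta\to0$ with $t_B$ bounded, $r\to r_0$ and $t_B-T(r)\to\tau$. We claim that, in law and with all moments,
$$
R_s\to{\cal R}_{\max(s-\tau,0)},\qquad{\cal R}_0=r_0.\eqno(15)
$$
If $r_0>0$, then $\tau=0$. The claim follows because the coefficients of (11) converge locally uniformly on $(0,\infty)$, and ${\cal R}$ reaches neither end of this interval. If $r_0=0$, let $t_\epsilon$ be the first time at which $R=\epsilon$. Optional stopping gives
$$
\langle t_\epsilon\rangle=F(\epsilon)-F(r)\to\tau+\epsilon^\gamma/\alpha,\qquad
{\rm Var}\,t_\epsilon=\Big\langle\int_0^{t_\epsilon}2aF'^2ds\Big\rangle\le C(\lambda^{-1}+\epsilon^\gamma)\langle t_\epsilon\rangle.
$$
Before $t_\epsilon$ we have $R\le\epsilon$, and after it the previous case applies. Letting $\epsilon\to0$ proves (15). The moments converge by (12).

\medskip
The second step introduces the clouds and their limit. Let $K_{s,t}(x)$ be the distribution at time $t$, in a fixed realization of $u$, of a particle that is at $x$ at time $s$. Write $K_t=K_{0,t}$ and $\nu K=\int K(x)\,d\nu(x)$. These kernels compose, and they are independent on disjoint time intervals. The Feynman--Kac formula and time reversal give
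$$
S_p(r,t)=\langle|P(\mu K_t)|^p\rangle,\qquad\mu=\delta_x-\delta_y,\quad|x-y|=r,\qquad P(\nu)=\int z\,d\nu(z).
$$
We build all the velocities from one white noise, with the filters $e^{-\eta^2k^2/2}$. We fix the frame by subtracting from each of them the value at the origin of the field with $\eta=1$. Up to a common translation, the law of the clouds is determined by the relative motion of particles. It is therefore independent of the frame, homogeneous and isotropic. It is also covariant under $x\to bx$, $\eta\to b\eta$, $t\to b^\gamma t$ at fixed $Sc$.

For a signed measure $\nu$ of zero mass, let $|\nu|$ be its total variation. Let $W(\nu)$ be the least cost, in mass times distance, of transporting its positive part onto its negative part. Put
$$
Q(\nu)=\min_{z_0}\int|z-z_0|^2|d\nu|,\qquad[\nu]_\ell=|\nu|+W(\nu)/\ell,
$$
$$
H_\gamma(\nu)^2=-\iint|z-w|^\gamma d\nu\,d\nu=c\int|\hat\nu|^2k^{-d-\gamma}d^dk,
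$$
and define $H_\xi$ likewise. Let $\phi_\rho$ be a smooth radial mollifier of radius $\rho$. The Cauchy--Schwarz inequality and Plancherel's identity give, for any $A>0$,
$$
|P(\nu)|\le W(\nu)\le(|\nu|Q)^{1/2},\qquad|\nu|\le CA^{d/2}\|\nu\|_{L^2}+Q/A^2,\qquad
\|\nu*\phi_\rho\|_{L^2}\le C\rho^{-(d+\gamma)/2}H_\gamma(\nu).\eqno(16)
$$
The last bound also holds with $\xi$ in place of $\gamma$. Moreover $W(\nu-\nu*\phi_\rho)\le\rho|\nu|$ and $Q(\nu*\phi_\rho)\le Q(\nu)+\rho^2|\nu|$. Consequently, if $|\nu|$ and all moments of $Q(\nu)$ stay bounded, $\langle H_\gamma^2\rangle\to0$ implies $\|W\|_p\to0$.

Let $K'$ be the kernel with $\eta'\le\eta/2$ and $Sc'=1$. Consider one particle of $K$ and one of $K'$. Their distance again has a generator of the form (11), with
$$
\eta''^2=(\eta^2+\eta'^2)/2,\qquad
2\kappa''=\kappa+\kappa'+c\int\big(e^{-\eta^2k^2/2}-e^{-\eta'^2k^2/2}\big)^2k^{-d-\xi}d^dk\asymp\eta^\xi.
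$$
For this mixed pair $T=O(1/\lambda)$. Expand $H_\gamma^2$ and apply (14) to the three kinds of pair. The terms $r^\gamma+\alpha s$ cancel, and for any probability measure $\nu$ with finite moments we get
$$
\langle H_\gamma^2(\nu K_s-\nu K_s')\rangle\le\iint\big[\alpha\,(t_B-T(|z-w|))+CE(|z-w|,s)\big]\,d\nu(z)\,d\nu(w).\eqno(17)
$$
At $Sc=1$ the right side vanishes as $\eta\to0$. The clouds are thus Cauchy in $\|W\|_p$ and have a limit $K^0$, the flow of kernels of Refs.~\cite{bgk,ljr}. Its pairs separate as ${\cal R}$, and (17) remains true with $K'=K^0$.

Since $\langle{\cal R}_s^\gamma\rangle=r^\gamma+\alpha s$, every $\nu$ of zero mass obeys the familiar statistical conservation law \cite{fgv}
$$
\langle H_\gamma^2(\nu K_s^0)\rangle=H_\gamma^2(\nu).\eqno(18)
$$
By (17) and (18) the composition rule passes to the limit. So do independence and the symmetries, and $K^0$ is scale invariant.

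\medskip
The third step shows that, after a time of order $\bar t$, the clouds are close to their limit in total variation. Let $\Pi_s$ be the density of the separation vector of a pair started at one point. The radial eigenfunction expansion of (11) reads
$$
\Pi_s(r)=\int_0^\infty e^{-s\omega}U_\omega(r)\,d\Sigma(\omega),\qquad{\cal M}U_\omega=-\omega U_\omega,\quad U_\omega(0)=1.
$$
By incompressibility $r^{d-1}a$ is nondecreasing. Differentiation then shows that $U_\omega^2+aU_\omega'^2/\omega$ is nonincreasing. Hence $|U_\omega|\le1$, and two integrations of the equation give $1-U_\omega\le\omega F$.

To bound $\Sigma$, take a ball about the origin, of radius $r_\omega$, on which $4\omega r^2\le d^2a(r)$. On it ${\cal M}e^{-2\omega F}\le-\omega e^{-2\omega F}$. Sturm's comparison gives $U_{\omega'}\ge e^{-2\omega F}$ there for all $\omega'\le\omega$. Parseval's identity for the indicator of the ball now yields
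$$
\Sigma([0,\omega])\le Cr_\omega^{-d}e^{4\omega F(r_\omega)}\le C\omega^\alpha e^{C\omega\bar t}.\eqno(19)
$$
For the last inequality, if $\omega\le c\lambda$ take $r_\omega^\gamma=c/\omega$ and use $F\le C(\bar t+r^\gamma)$. If $\omega>c\lambda$ take $r_\omega^2=\kappa/\omega$. Then $\omega F(r_\omega)\le1$ and $r_\omega^{-d}\asymp(\omega/\lambda)^{d/2}\lambda^\alpha e^{d\lambda t_B}$, which suffices because $\alpha>d/2$.

The mean squared $L^2$ distance between a cloud and its translate by a length $\rho$ is $2[\Pi_s(0)-\Pi_s(\rho)]$. By (19) this is at most $CF(\rho)s^{-1-\alpha}$ when $s\ge C\bar t$. We insert this in the middle inequality of (16), bound $Q$ by (12), and optimize $A$. Since a difference of two probability measures has total variation at most 2, the bound on the mean extends to every $p$:
$$
\big\|\,|K_s(x)-K_s(x)*\phi_\rho|\,\big\|_p\le C[(\bar t+\rho^\gamma)/s]^\beta.\eqno(20)
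$$
By lower semicontinuity, (20) holds for $K^0$ with $\bar t=0$.

For a point source and $s\ge\bar t$, (17) gives $\langle H_\gamma^2\rangle\le Cs(\bar t/s)^{\xi/2}$. Through (16) this controls the total variation of $(K_s(x)-K_s^0(x))*\phi_\rho$. Choose $\rho^\gamma/s$ to be a small power of $\bar t/s$ and remove the mollifier by (20). The first inequality of (16) then controls $W$ as well, and we obtain
$$
\big\|\,[K_s(x)-K_s^0(x)]_\ell\,\big\|_p\le C(\bar t/s)^\beta,\qquad s=\ell^\gamma\ge\bar t.\eqno(21)
$$

\medskip
The fourth step proves the power law (6). On measures of zero mass define $N_t(\nu)=\|P(\nu K_t)\|_p$, and let $n_t(r)=N_t(\mu)=S_p^{1/p}$. A superscript 0 refers to $K^0$. The seminorm $N_t$ is invariant under translations and rotations. Two points at distance $r$ can be joined by at most $2+r/\ell$ steps of length exactly $\ell$, so $n_t(r)\le(2+r/\ell)n_t(\ell)$. Integrating over an optimal transport plan gives
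$$
N_t(\nu)\le n_t(\ell)\,[\nu]_\ell\quad\hbox{for every }\ell>0,\eqno(22)
$$
and likewise for $N_t^0$.

The dipole moment $P(\nu K_t)$ is a continuous martingale, so $N_t$ increases with $t$. By (4), its quadratic variation grows at the rate $c\int|\widehat{\nu K_t}|^2e^{-\eta^2k^2}k^{-d-\xi}d^dk$. Put $\mu_t=\mu K_t^0$. The Burkholder--Davis--Gundy and Doob inequalities, followed by Fatou's lemma, give
$$
\Big\|\Big(\int_0^tH_\xi^2(\mu_s)\,ds\Big)^{1/2}\Big\|_p\le C\|P(\mu_t)\|_p.\eqno(23)
$$
This is where $p>1$ is needed.

Take $r=1$ and $t=\ell^\gamma$, and set
$$
g(\ell)=\|P(\mu_t)\|_p,\qquad m(\ell)=\big\|\,|\mu_t|\,\big\|_p,\qquad q(\ell)=\|Q(\mu_t)\|_p.
$$
The function $g$ is nondecreasing and at least 1, and scaling gives $n_t^0(r)=r\,g(L/r)$ for all $r$ and $t$. The central estimate is that the dipole moment controls the whole measure:
$$
m(\ell)\le Cg(\ell)/\ell,\qquad q(\ell)\le C\ell g(\ell),\qquad\ell\ge1.\eqno(24)
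$$

To prove it, let $\Lambda$ be the supremum of $\ell m/g$ over a finite interval $[1,\ell_1]$. If $z_0$ is the optimal centre of $\nu$, then
$$
Q(\nu K_s^0)\le\int|d\nu(w)|\iint|z-z'|^2K_s^0(w,dz)\,K_s^0(z_0,dz').
$$
By Jensen's inequality and (12), the inner double integral has $p$-norm at most $2|w-z_0|^2+Cs^{2/\gamma}$. Independence therefore gives $q(4\ell)\le2q(\ell)+C\ell^2m(\ell)$. We divide by $4\ell g(4\ell)$ and iterate, using the monotonicity of $g$. The result is $q\le C(1+\Lambda)\ell g$ on $[1,\ell_1]$.

Next let $t=\ell^\gamma\ge4$, $t/2\le s\le t$ and $\epsilon<1$. Total variation cannot increase in time, so (16) with radius $A\ell$ gives
$$
|\mu_t|\le|\mu_s-\mu_s*\phi_{\epsilon\ell}|+\frac{Q(\mu_s)+\ell^2|\mu_s|}{A^2\ell^2}+C_{A,\epsilon}\,\ell^{-\xi/2}H_\xi(\mu_s).\eqno(25)
$$
Write $\mu_s=\mu_{t/4}K^0_{t/4,s}$. By independence and (20), the first term has $p$-norm at most $C\epsilon^\beta m(4^{-1/\gamma}\ell)$. We average (25) over $s$ and apply (23) to the last term, noting that $\ell^{-\xi/2}t^{-1/2}=1/\ell$. For $t\le4$ the ratio $\ell m/g$ is bounded trivially. Thus
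$$
\Lambda\le C(\epsilon^\beta+A^{-2})(1+\Lambda)+C_{A,\epsilon}.
$$
A small $\epsilon$ and a large $A$ bound $\Lambda$ independently of $\ell_1$. This proves (24).

We now show that $g$ is multiplicative up to constants. Take $s=b^\gamma$ and $t=(bb')^\gamma$, with $b\ge1$ and $b'>0$. By independence, $\|P(\mu_{s+t})\|_p=\|N_t^0(\mu_s)\|_p$. By (16) and (24), $\|[\mu_s]_b\|_p\le Cg(b)/b$. Since $n_t^0(b)=b\,g(b')$, (22) gives
$$
g(bb')\le Cg(b)g(b').\eqno(26)
$$

The explicit law of ${\cal R}$ shows that
$$
S_2^0(r,1)=\langle{\cal R}_1^2\rangle_{{\cal R}_0=r}-\langle{\cal R}_1^2\rangle_{{\cal R}_0=0}\asymp r^\gamma,\qquad r\le1.
$$
This gives $\zeta_2=\gamma$. The higher moments are bounded by (12), so interpolation gives $g(b)/b=n_1^0(1/b)\to0$ as $b\to\infty$, for every $p$.

For the reverse of (26), take a radial Schwartz function $\psi$ of unit integral whose Fourier transform has compact support. Let $\psi_\rho$ be its dilation to scale $\rho$, and put ${\cal G}=N_t^0(\partial_1\psi_\rho)$. Replacing two point masses at distance $B\rho$ by translates of $\psi_\rho$, and using (22), gives
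$$
n_t^0(B\rho)\le B\rho\,{\cal G}+Cn_t^0(\rho).
$$
By (26), $n_t^0(\rho)\le C[g(B)/B]\,n_t^0(B\rho)$. For a large fixed $B$ the last term can therefore be absorbed, and ${\cal G}\ge c\,n_t^0(\rho)/\rho=c\,g(L/\rho)$.

Because $\hat\psi$ has compact support, $\partial_i\partial_j\psi_\rho$ is the convolution of $\partial_j\psi_\rho$ with a Schwartz function of $L^1$ norm at most $C/\rho$. Hence $N_t^0(\partial_i\partial_j\psi_\rho)\le C{\cal G}/\rho$. Expand $\nu*\psi_\rho$ by Taylor's formula about the centre of $\nu$. The first-order term is a translate of $-P(\nu)\cdot\nabla\psi_\rho$, whose seminorm is $|P(\nu)|{\cal G}$ by isotropy. The remainder is a superposition of translated second derivatives, of total weight at most $CQ(\nu)$. Thus
$$
CN_t^0(\nu)\ge N_t^0(\nu*\psi_\rho)\ge{\cal G}\,\big[\,|P(\nu)|-CQ(\nu)/\rho\,\big].\eqno(27)
$$
Set $\nu=\mu_s$ and $\rho=Ab$. By (24), for a large fixed $A$ the correction has $p$-norm at most $g(b)/2$. It follows that $\|P(\mu_{s+t})\|_p\ge c\,g(b)g(b'/A)$. For $b'\ge1$ the left side is at most $g(2^{1/\gamma}bb')$. By (26), fixed factors in the argument change $g$ only by bounded factors. Therefore $g(bb')\asymp g(b)g(b')$ for $b,b'\ge1$.

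Fekete's lemma, applied to the submultiplicative function $Cg$ and the supermultiplicative function $cg$, gives $g(b)\asymp b^{1-h}$ for some $h\le1$. We have $h>0$ because $g(b)/b\to0$. This is (6), with $\zeta_p=ph$. After rescaling, (24) also gives
$$
\big\|\,|\mu K_s^0|\,\big\|_p\le C(r/\ell)^h,\qquad s=\ell^\gamma,\eqno(28)
$$
which is trivially true for $r>\ell$ as well.

\medskip
The fifth step proves the anomaly (7). We first show that the flow has a definite chance of doubling $H_\gamma$. Given $M,\epsilon>0$, there are $s,\epsilon'>0$ such that every $\nu$ of zero mass satisfies
$$
|\nu|+Q(\nu)\le M,\quad H_\gamma(\nu)\ge\epsilon\quad\Longrightarrow\quad
{\rm Prob}\{H_\gamma(\nu K_s^0)\ge2H_\gamma(\nu)\}\ge\epsilon'.\eqno(29)
$$

Centre $\nu$ at the origin. Choose a symmetric traceless matrix $\sigma$ for which the mean of $|e^\sigma z|^\gamma$ over the unit sphere is at least 9. Let $\nu_\sigma$ be the image of $\nu$ under $e^\sigma$. Averaging over the orientations of $\nu$ shows that $H_\gamma(\nu_\sigma)\ge3H_\gamma(\nu)$ for one of them. By isotropy we may assume that orientation.

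Let $v$ be a smooth, odd, divergence-free field of compact support, equal to $\sigma z$ near the origin, and put $v_b(z)=b\,v(z/b)$. The Lipschitz constant of $v_b$ is independent of $b$. Its time-one flow is bounded by $C|z|$, and equals $e^\sigma z$ for $|z|\le cb$. Shift the noise so as to add $v_b/s$ to the unfiltered velocity during $[0,s]$, with $s\le1$. The frame is unaffected because $v_b$ is odd. By the Cameron--Martin theorem, the shifted law has a density whose second moment is $e^{C_b/s}$.

The random part of the velocity has local diffusivity at most $C(1+|z|^\xi)$. Under the shifted law, Gronwall's inequality thus shows that a particle started at $z$ ends within a mean distance $Cs^{1/2}(1+|z|)$ of the time-one flow of $v_b$. This holds for all small $\eta$ at $Sc=1$, and hence for $K^0$. Since $H_\gamma(\delta_z-\delta_w)=\sqrt2\,|z-w|^{\gamma/2}$, the triangle inequality gives
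$$
\langle H_\gamma(\nu K_s^0-\nu_\sigma)\rangle_{\rm shifted}\le CM(b^{-1}+s^{\gamma/4}).
$$
Choose $b$ and $s$ to make this less than $\epsilon/2$. The event in (29) then has shifted probability at least $1/2$. By the Cauchy--Schwarz inequality its true probability is at least $e^{-C_b/s}/4$, which proves (29).

Suppose now that $\zeta_p=p\gamma/2$ for some $p\ne2$. Take $r=1$. By (18), $Z_t=H_\gamma^2(\mu_t)$ is a nonnegative martingale, so it converges almost surely along any increasing sequence of times. For $t=\ell^\gamma\ge1$, let $\nu$ be $\mu_t$ with lengths divided by $\ell$ and masses multiplied by $\ell^{\gamma/2}$. Then $H_\gamma^2(\nu)=Z_t$.

By (6) and our supposition, both $\|P(\nu)\|_2$ and $\|P(\nu)\|_p$ are of order one. The Paley--Zygmund inequality gives $|P(\nu)|\ge c$ with probability at least $c$. By (24) at order two, $|\nu|+Q(\nu)$ has a bounded second moment. For a large fixed $M$, the conditions $|P(\nu)|\ge c$ and $|\nu|+Q(\nu)\le M$ therefore hold together with probability at least $c/2$. Since $|\hat\nu(k)|\ge|k\cdot P(\nu)|-Mk^2/2$, they imply $H_\gamma(\nu)\ge\epsilon$ for a fixed $\epsilon>0$.

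Scale invariance, independence and (29) now give
$$
{\rm Prob}\{Z_{(1+s)t}-Z_t\ge3\epsilon^2\}\ge c\epsilon'/2\qquad\hbox{for all }t\ge1.
$$
This contradicts the convergence of $Z$ along the times $(1+s)^j$. Hence $\zeta_p/p\ne\gamma/2$. By H\"older's inequality $\zeta_p/p$ is nonincreasing, so (7) follows and (A) is proved.

\medskip
The sixth step restores viscosity and diffusivity one octave of time at a time, in the manner of large-scale regularity arguments in homogenization \cite{al}. Let $t_j=2^{-j}t=\ell_j^\gamma$ and $Y_j=P(\mu K^0_{0,t_j}K_{t_j,t})$. Then
$$
Y_{j+1}-Y_j=P\big(\mu K^0_{0,t_{j+1}}\,(K-K^0)_{t_{j+1},t_j}\,K_{t_j,t}\big).
$$
The three factors are independent. We bound the first by (28), the second by (21), and the third by (22) together with $N_{t-t_j}\le N_t$. For $t_{j+1}\ge\bar t$ this gives
$$
\|Y_{j+1}-Y_j\|_p\le C(r/\ell_j)^h(\bar t/t_j)^\beta\,n_t(\ell_j).\eqno(30)
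$$
For $\bar t\le r^\gamma\le t$, let $J$ be the last index with $\ell_J\ge r$. By (21) and (22), the remaining difference $P(\mu K_t)-Y_J$ obeys the same bound with $j=J$. Summing the geometric series, we find
$$
|n_t(r)-n_t^0(r)|\le Cr^h(\bar t/r^\gamma)^\beta\sup_{r\le\ell\le L}n_t(\ell)/\ell^h.\eqno(31)
$$

Let $\Lambda'$ be the supremum of $n_t(\ell)/\ell^h$ over $A\bar t\le\ell^\gamma\le t$. It is finite by (12). Equations (6) and (31) give $\Lambda'\le CL^{1-h}+CA^{-\beta}\Lambda'$, and a large fixed $A$ absorbs the last term. The remaining scales, $\bar t\le\ell^\gamma\le\min(A\bar t,t)$, are covered by (22) and $n_t(L)\le CL$. Therefore
$$
n_t(\ell)\le C\ell^hL^{1-h},\qquad\bar t\le\ell^\gamma\le t.\eqno(32)
$$
Substituting (32) in (31) proves (B).

\medskip
The last step proves (C). Take any sequence of admissible parameters with $Sc\to\infty$, and rescale so that $t_B=1$. Then $\lambda=\frac12\ln Sc\to\infty$, $\eta\to0$ and $\bar t\to1$. The distance $r$ stays bounded, while $t\ge2$ is unrestricted. Passing to a subsequence, we may assume that $r\to r_0$ and $T(r)\to T_0\ge\min(2\delta,1)$.

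Let $X$ and $Y$ be the positions at time 1 of particles started from $x$ and $y$, and put $\tilde\mu=\delta_X-\delta_Y$. By (15), $|X-Y|\to{\cal R}_{T_0}$ with all moments. By independence,
$$
\langle|P(\tilde\mu K^0_{1,t})|^p\rangle=\langle S_p^0(|X-Y|,t-1)\rangle.
$$
The functions $n^0_{t-1}(\rho)/L^{1-h}$ have the common modulus of continuity $C(\rho^h+\rho)$, by (6) and the triangle inequality. The last average is therefore asymptotic to the one in (9), and its $p$-th root is at least $c_\delta L^{1-h}$. It remains to show that
$$
\|P(\mu K_t-\tilde\mu K^0_{1,t})\|_p=o(L^{1-h}).\eqno(33)
$$

We first treat a bounded time $s\ge2$. Let $\nu=K_1(x)$, and let $R_1$ be the distance between two particles of this cloud. By (15) with $\tau=1$, $\langle R_1^\gamma\rangle\to0$. Write
$$
K_s(x)-K^0_{1,s}(X)=\nu(K-K^0)_{1,s}+(\nu-\delta_X)K^0_{1,s}.
$$
By (18), the second term has $\langle H_\gamma^2\rangle=\langle R_1^\gamma\rangle$. By (17), the first has $\langle H_\gamma^2\rangle\le\alpha[1-\langle T(R_1)\rangle]+o(1)$, which equals $\langle R_1^\gamma\rangle+o(1)$ by (14). Both tend to zero. In words, at time $t_B$ the cloud is still pointlike, but it has used up its delay. The same holds at $y$, so
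$$
\|W(\Delta)\|_p\to0,\qquad\Delta\equiv\mu K_s-\tilde\mu K^0_{1,s},\eqno(34)
$$
uniformly for bounded $s$.

Now fix a large $s_0$, and put $s=1+2^{-J}(t-1)$, where $J\ge0$ is the least integer for which $s\le1+s_0$. If $J=0$, then $s=t$ and (34) suffices. Otherwise $s>1+s_0/2$, and we write
$$
\mu K_t-\tilde\mu K^0_{1,t}=\Delta K_{s,t}+\tilde\mu K^0_{1,s}(K-K^0)_{s,t}.
$$
For the second term, condition on $X,Y$ and sum (30) over $j<J$, using (32). Its dipole moment has $p$-norm at most $C_\delta s_0^{-\beta}L^{1-h}$. For the first term, (22) and (32) give the bound $CL^{1-h}\|\,|\Delta|+W(\Delta)\|_p$. Here
$$
|\Delta|\le|\mu(K_s-K_s^0)|+|\mu K_s^0|+|\tilde\mu K^0_{1,s}|,
$$
and the right side has $p$-norm at most $C_\delta s_0^{-\beta}$ by (21) and (28). We let $Sc\to\infty$, use (34), and then let $s_0\to\infty$. This proves (33). Since the sequence was arbitrary, (C) holds uniformly.

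\medskip
Two consequences could be tested in simulations. First, by (10) the flatness below the viscous scale obeys
$$
S_4/S_2^2\asymp[\lambda t/\ln(r/\eta_B)]^{\,2-\zeta_4/\zeta_2},
$$
and the exponent is positive by (7). A Batchelor range fed by a long inertial range is thus strongly intermittent, and its flatness at $r=\eta$ falls as a power of $\ln Sc$ at fixed $\lambda t$.

Second, (9) leaves no free amplitude. We have proved (6) only up to bounded factors. If it holds in the sharper form $S_p^0\simeq C_pL^{p-\zeta_p}r^{\zeta_p}$ for $r\ll L$, then for $r\le\eta$ and $t\gg t_B$ Eq.~(9) becomes
$$
S_p\simeq C_p\,\frac{\Gamma(\alpha+\zeta_p/\gamma)}{\Gamma(\alpha)}\,L^{p-\zeta_p}\left[\frac1\lambda\ln\frac r{\eta_B}\right]^{\zeta_p/\zeta_2}.
$$

In summary, logarithmic scaling with anomalous exponents follows from the advection--diffusion equation in the Kraichnan model. Its normalized exponents equal those of the inertial range because, by (9), the two ranges sample the same increments. The exponents are shown to exist and to be anomalous, though their values for $p\ne2$ are not computed. The logarithmic law requires a large Schmidt number, and our proof omits the lowest fraction $2\delta$ of the interval from $\ln\eta_B$ to $\ln\eta$, with $\delta$ arbitrarily small. The argument relies on the independence of the velocity at different times. It does not cover Navier--Stokes velocity increments or temperature in air, for which the fits of Ref.~\cite{sb} remain empirical.

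\end{document}
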